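\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\Vect}{Vec}
\DeclareMathOperator{\sVec}{sVec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Alt}{Alt}
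\DeclareMathOperator{\gr}{gr}

\numberwithin{equation}{section}

\begin{document}

\title{Lifting braided fusion categories to characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every braided fusion category over an algebraically closed field of characteristic $p>0$ lifts to a braided fusion category in characteristic zero, whatever its global dimension. In particular, every symmetric fusion category without nontrivial super-Tannakian subcategories is the reduction of a modular category. The obstructions to lifting do not vanish. We count them, using the homology of linearly reductive Lie algebras in the Verlinde category $\Ver_p$, and deduce that the deformation ring of such a symmetric category is a finite flat complete intersection over the Witt vectors.
\end{abstract}

\maketitle

\section{Introduction}

Our goal is to show that all braided fusion categories over an algebraically closed field $k$ of characteristic $p>0$ come from characteristic zero. For categories of nonzero global dimension this was proved by Etingof, Nikshych and Ostrik \cite[Section 9]{eno}, following the lifting theorem of Etingof and Gelaki for semisimple cosemisimple Hopf algebras \cite{eg1}. Both proofs rest on the vanishing of deformation cohomology. They do not reach the categories which are peculiar to characteristic $p$, such as the Verlinde category $\Ver_p$, $p\ge5$.

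Symmetric categories are the main source of such examples. Ostrik \cite{o} showed that every symmetric fusion category over $k$ has a fiber functor to $\Ver_p$. Etingof and Gelaki \cite{eg2,eg3} constructed fiber functors on finite symmetric integral categories with the Chevalley property, and by \cite{cf,oai} every finite symmetric tensor category maps to one of the categories $\Ver_{p^n}$ of \cite{beo}. These results describe symmetric categories by group schemes in Verlinde categories, but do not say which group schemes occur. In the semisimple case Coulembier, Etingof and Ostrik \cite[Conjecture 4.1]{ceo} expect that, up to pointed factors and equivariantization, one gets only reductions of categories attached to quantum groups. Their conjecture thus predicts that every symmetric fusion category has a braided lift to characteristic zero. We prove this prediction without any classification, and extend it to all braided fusion categories.

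Let $W$ be the ring of Witt vectors of $k$. We say that a braided fusion category over $k$ \emph{lifts to characteristic zero} if the matrices of its associator and braiding are reductions of a solution of the pentagon and hexagon equations over the ring of integers $O$ of a finite extension of $W[1/p]$. Over an algebraic closure of $W[1/p]$ such a solution defines a braided fusion category with the same Grothendieck ring, called the \emph{generic fiber} of the lift.

\begin{theorem}\label{main}
Every braided fusion category over an algebraically closed field of characteristic $p>0$ lifts to characteristic zero.
\end{theorem}

In the essential case we have a more precise statement. Let $V_1=\one,V_2,\dots,V_{p-1}$ be the simple objects of $\Ver_p$.

\begin{theorem}\label{modular}
Let $p\ge5$, and let $\cC$ be a symmetric fusion category over $k$ whose only super-Tannakian subcategory is $\Vect$. Let $G$ be the corresponding group scheme in $\Ver_p$, and let $s$ be the multiplicity of $V_3$ in $\Lie(G)$.
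\begin{enumerate}
\item The versal ring of braided deformations of $\cC$ has the form
$$W[[x_1,\dots,x_s]]/(f_1,\dots,f_s),$$
and it is finite and flat over $W$.
\item The generic fiber of every lift of $\cC$ to characteristic zero is modular.
\end{enumerate}
\end{theorem}

Over $\mathbb{C}$ there are finitely many braided fusion categories of each rank \cite{jmnr}. Since the pentagon and hexagon equations have integer coefficients, Theorem \ref{main} gives the following.

\begin{corollary}
The Grothendieck ring of a braided fusion category over any algebraically closed field is the Grothendieck ring of a complex braided fusion category. In particular, only finitely many based rings of a given rank arise from braided fusion categories in all characteristics together.
\end{corollary}

\begin{remark}
(1) By Deligne's theorem \cite{de2}, a symmetric category which is not integral has no symmetric lift. Ramification is also unavoidable. For $p=5$ we have $V_3\ot V_3=\one\oplus V_3$, and the equation $d^2=1+d$ has no solution in $W$.

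(2) We do not prove \cite[Conjecture 4.1]{ceo}, and we do not know whether all fusion categories without a braiding lift.
\end{remark}

As in \cite{eg2,eg3}, we study the associator and the braiding through the Hochschild cohomology of the function algebra of a group scheme. The new point is that deformation parameters and obstructions are equal in number. Parameters come from invariant quadratic forms on $\Lie(G)$, and obstructions come from copies of $V_3$ in $\Lie(G)$. The equality is an analog in $\Ver_p$ of Kostant's theorem \cite{kt} on the principal $\mathfrak{sl}_2$.

In Section 2 we show that a lift of the M\"uger center extends to the whole category, which reduces Theorem \ref{main} to symmetric categories. Section 3 contains the Lie theory in $\Ver_p$. Both theorems are proved in Section 4.

\section{Reduction to symmetric categories}

General references for tensor categories are \cite{egno,eo}. A tensor functor is \emph{surjective} if every object of its target is a subquotient of an object in its image. We will use repeatedly the following result \cite[Theorem 2.5]{eo}.

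\begin{proposition}\label{surj}
A surjective tensor functor between finite tensor categories takes projective objects to projective objects. In particular, if its source is a fusion category then so is its target. \qed
\end{proposition}

In this section $\cC$ is a fusion category over $k$ with braiding $c$. We write $\cC^{\rm rev}$ for the same category with the inverse braiding, $\cC'$ for its M\"uger center, and $\cZ(\cC)$ for its Drinfeld center. We often omit the sign $\ot$ between objects.

\subsection{Lifts}
By a \emph{coefficient ring} we mean a complete local Noetherian $W$-algebra $R$ with residue field $k$. A \emph{small extension} is a surjection $R'\to R$ of such rings with kernel $\eps R'\cong k$.

Fix bases of the spaces $\Hom(Z,XY)$ for simple $X,Y,Z$. A \emph{lift} of $\cC$ over $R$ is a solution over $R$ of the pentagon and hexagon equations which reduces to the given one. It defines an $R$-linear braided category whose objects are direct sums of the simple objects of $\cC$, with $\Hom(X,Y)=\delta_{X,Y}R$ for simple $X,Y$. This category has a unit and duals, because a morphism whose reduction is invertible is invertible. Two lifts are \emph{equivalent} if they differ by a \emph{twist}, i.e., by a change of the chosen bases which reduces to the identity.

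Equivalence classes of lifts form the quotient of a prorepresentable functor by a smooth formal group. By \cite{sc} this quotient has a hull, which we call the \emph{versal ring} of $\cC$.

\subsection{Two complexes}
Let $L=\bigoplus_X X\ot X^*$ be the coend of $\cC$, the sum being over simple objects. It comes with a universal natural morphism $X\to LX$. Together with the braidings $c_{X,L}$, this gives a morphism $X_1\cdots X_n\to L^{\ot n}X_1\cdots X_n$, which identifies $\Hom(L^{\ot n},M)$ with the space
$$C^n(M):=\{\text{natural morphisms } X_1\cdots X_n\to MX_1\cdots X_n\}.$$
The universal morphism for $X_1X_2$ defines a product on $L$, and the identity of $X$ defines an augmentation. A fusion subcategory $\cB$ has its own coend, which is a subalgebra $L_\cB\subset L$. We recall two standard facts (see \cite{maj,bv}).
\begin{enumerate}
\item[(L1)] An $L_\cB$-module in $\cC$ is the same as an object $M\in\cC$ with a half-braiding $XM\to MX$, $X\in\cB$. The trivial action corresponds to $c_{X,M}$. In particular, $L$-modules form the category $\cZ(\cC)$.
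\item[(L2)] $L$ is the image of the commutative algebra $\bigoplus_X X\boxtimes X^*$ under the braided functor $\cC^{\rm rev}\boxtimes\cC\to\cZ(\cC)$. Its half-braiding against objects of $\cC'$ is $c$. Hence every subobject of $L$ which lies in $\cC'$ is central.
\end{enumerate}

Let $B_\bullet(L)=L^{\ot\bullet}$ be the bar complex, with homology $\Tor^L_\bullet(\one,\one)\in\cC$. The induced differential on $C^\bullet(M)=\Hom(B_\bullet(L),M)$ is
$$df=(c_{X_0,M}\ot1)(1\ot f)+\sum_{i=1}^n(-1)^if_{X_0,\dots,X_{i-1}X_i,\dots,X_n}+(-1)^{n+1}f\ot1 .$$
It vanishes on $C^0(M)$. For $M=\one$ we get the Davydov--Yetter complex \cite{da,y}, whose cohomology we denote by $H^\bullet(\cC)$. As $\cC$ is semisimple,
$$H^n(\cC)=\Hom(\Tor_n^L(\one,\one),\one).$$

For the braiding we need a double complex. For $i,j\ge1$ let $C^{i,j}$ be the space of natural morphisms $XY\to YX$, where $X=X_1\cdots X_i$ and $Y=Y_1\cdots Y_j$. Let $d'$ be the differential in the variables $X$ with the same middle terms and signs as above, and with outer terms $(c_{X_0,Y}\ot1)(1\ot f)$ and $(f\ot1)(1\ot c_{X_i,Y})$. Define $d''$ in the variables $Y$ in the same way, with outer terms $(1\ot f)(c_{X,Y_0}\ot1)$ and $(1\ot c_{X,Y_j})(f\ot1)$. Let $L^{\rm rev}$ be the coend of $\cC^{\rm rev}$.

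\begin{lemma}\label{double}
There is an isomorphism of double complexes
$$C^{i,j}\cong\Hom(B_i(L)\ot B_j(L^{\rm rev}),\one),\qquad i,j\ge1,$$
compatible with restriction to fusion subcategories.
\end{lemma}

\begin{proof}
To $f:X\to MX$ and $g:MY\to Y$ assign the morphism
$$(g\ot1)(1\ot c_{X,Y})(f\ot1):XY\to YX.$$
By rigidity and semisimplicity this gives an isomorphism
$$\bigoplus_{M\ \rm simple}\Hom(X,MX)\ot\Hom(MY,Y)\cong\Hom(XY,YX).$$
By naturality of $c$, the differential $d'$ acts on $f$ as the differential of $C^\bullet(M)$, while $d''$ acts on $g$ with outer terms $(1\ot g)(c_{M,Y_0}\ot1)$ and $g\ot1$. After dualizing $M$, the latter is the differential of $C^\bullet(M^*)$ for $\cC^{\rm rev}$.
\end{proof}

Take a lift of $\cC$ over $R$ and a small extension $R'\to R$. If we extend the associator to $R'$ arbitrarily, the defect of the pentagon equation is $\eps$ times a cocycle in $C^4(\one)$. Changing the extension by $\eps\phi$ changes this cocycle by $d\phi$, and the twist $1+\eps j$ changes $\phi$ by $dj$, up to signs (see \cite{da,y} and \cite[Sections 7 and 9]{eno}).

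Suppose the pentagon equation holds over $R'$, so that we may suppress associators. Extend $c$ to $R'$ arbitrarily, and define $h'\in C^{2,1}$ and $h''\in C^{1,2}$ by
\begin{equation}\label{defects}
\begin{aligned}
c_{X_1X_2,Y}&=(c_{X_1,Y}\ot1)(1\ot c_{X_2,Y})+\eps h',\\
c_{X,Y_1Y_2}&=(1\ot c_{X,Y_2})(c_{X,Y_1}\ot1)+\eps h''.
\end{aligned}
\end{equation}
Expanding each of $c_{X_1X_2X_3,Y}$, $c_{X_1X_2,Y_1Y_2}$ and $c_{X,Y_1Y_2Y_3}$ in two ways, we get
$$d'h'=0,\qquad d''h'=d'h'',\qquad d''h''=0 .$$
Replacing $c$ by $c+\eps b$ subtracts $(d'b,d''b)$ from $(h',h'')$. Thus $(h',h'')$ defines a class in the third cohomology of the total complex of $C^{\bullet,\bullet}$. For the given associator, the braiding extends to $R'$ if and only if this class is zero.

\begin{proposition}\label{extend}
Let $\cB\subset\cC$ be a fusion subcategory such that
$$\Tor^{L_\cB}_\bullet(\one,\one)\to\Tor^L_\bullet(\one,\one)$$
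is an isomorphism, both for $\cC$ and for $\cC^{\rm rev}$. Then every lift of $\cB$ extends to a lift of $\cC$, uniquely up to equivalence.
\end{proposition}

\begin{proof}
Restriction of cochains to $\cB$ is surjective. By the hypothesis, Lemma \ref{double} and the K\"unneth formula, it is a quasi-isomorphism on $C^\bullet(\one)$ and on the total complex of $C^{\bullet,\bullet}$. So in both cases the cochains vanishing on $\cB$ form an acyclic complex.

It suffices to treat a small extension. Extend the associator so that it agrees with the prescribed one on $\cB$. The pentagon defect vanishes on $\cB$, so it can be removed by a correction vanishing on $\cB$. The same argument then applies to the braiding.

Given two extensions, their associators differ by a $3$-cocycle vanishing on $\cB$, so they agree after a twist which is trivial on $\cB$. The braidings then differ by a cocycle in $C^{1,1}$ vanishing on $\cB$. This is the lowest term of an acyclic complex, so the cocycle is zero.
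\end{proof}

\subsection{The M\"uger center}

\begin{proposition}\label{center}
Every lift of $\cC'$ extends to a lift of $\cC$.
\end{proposition}

\begin{proof}
We verify the hypothesis of Proposition \ref{extend} for $\cB=\cC'$. The argument for $\cC^{\rm rev}$ is the same. By (L2), the subalgebra $L':=L_{\cC'}$ is central in $L$, so $\overline L:=L\ot_{L'}\one$ is an algebra.

By (L1), restriction from $L$-modules to $L'$-modules is a tensor functor between finite tensor categories. It is surjective, since $L'\ot X\subset L\ot X$. By Proposition \ref{surj}, $L$ is projective over $L'$, and therefore
\begin{equation}\label{base}
\Tor^{L'}_\bullet(\one,\one)=\Tor^L_\bullet(\one,\overline L).
\end{equation}

Next we show that $\overline L$ is semisimple. By (L1), its modules form the centralizer of $\cC'$ in $\cZ(\cC)$. The subcategories $\cC$ and $\cC^{\rm rev}$ of $\cZ(\cC)$ are each other's centralizers, and they intersect in $\cC'$. So $\cC'$ is the centralizer of the tensor subcategory $\cD$ which they generate. The M\"uger center of $\cZ(\cC)$ is trivial, and hence every tensor subcategory of $\cZ(\cC)$ equals its double centralizer \cite[Section 4]{sh}. Thus $\overline L$-modules form the category $\cD$. It is semisimple by Proposition \ref{surj}, applied to $\cC^{\rm rev}\boxtimes\cC\to\cD$.

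It follows that $\overline L=\one\times N$ as an algebra, the first projection being the augmentation. Lift the idempotent of the first factor to a morphism $z:\one\to L$. By (L2), $z$ is central. It acts by $1$ on $\one$ and by $0$ on $N$, so $\Tor_\bullet^L(\one,N)=0$. Now \eqref{base} gives the required isomorphism.
\end{proof}

\section{Linearly reductive group schemes in $\Ver_p$}

In this section $p\ge5$, and group schemes are finite group schemes in $\Ver_p$. For such $G$ we put $kG:=\cO(G)^*$, and $\Lie(G)\subset kG$ is the object of primitive elements. We call $G$ \emph{linearly reductive} if the category $\Rep(G)$ of all its representations in $\Ver_p$ is semisimple. This property passes to quotients and, by Proposition \ref{surj}, to subgroups. An object $X$ is \emph{invariantless} if $\Hom(\one,X)=0$. Formulas written with elements stand for the corresponding multilinear identities between morphisms.

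\subsection{Koszul complexes}
We recall from \cite[Section 2]{eov} that $S^iV_m=0$ for $m\ge2$ and $i>p-m$. For $2\le m\le p-2$ we also have $\Lambda^jV_m=0$ for $j>m$. In this range $S^{p-m}V_m$ and $\Lambda^mV_m$ are invertible, and they equal $\one$ if $m$ is odd.

For $X\in\Ver_p$ let $\overline SX$ be the quotient of the Hopf algebra $SX$ by the elements $x^p$, $x\in\Hom(\one,X)$. Let $\Kos(X):=\overline SX\ot\Lambda X$, with the Koszul differential. The term $\overline S^iX\ot\Lambda^jX$ has \emph{degree} $j$ and \emph{weight} $i+j$. The next lemma is essentially contained in \cite{e,v}.

\begin{lemma}\label{koszul}
Let $X\in\Ver_p$.
\begin{enumerate}
\item The object of primitive elements of $\overline SX$ is $X$.
\item The only homology of $\Kos(X)$ of weight less than $p$ is $H_0=\one$. In degrees $1,\dots,4$ the homology is spanned by products of classes of weight $p$.
\item $H_1(\Kos(X))\cong\Hom(\one,X)\ot\one$. If $V_2$ occurs in $X$ then $H_2(\Kos(X))\ne0$.
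\item If neither $V_1$ nor $V_2$ occurs in $X$ then $H_2(\Kos(X))=0$, and $H_3(\Kos(X))$ is naturally isomorphic to $\Hom(V_3,X)^{(1)}\ot\one$, where $(1)$ denotes the Frobenius twist.
\end{enumerate}
\end{lemma}

\begin{proof}
Both $\overline S$ and $\Kos$ take direct sums to tensor products, so we first let $X$ be simple. Then $\overline S^nX=0$ for $n\ge p$. For $1<n<p$, the component $\overline S^nX\to\overline S^{n-1}X\ot X$ of the coproduct is injective, because its composition with the product is multiplication by $n$. This proves (1).

For $X=\one$, the higher homology of $\Kos(X)$ is one copy of $\one$, of degree $1$ and weight $p$. For other simple $X$, the de Rham differential is a homotopy between zero and multiplication by the weight. So the complex is exact in weights prime to $p$. If $X=V_m$ with $2\le m\le p-2$, the only nonzero term of weight $\ge p$ is $S^{p-m}V_m\ot\Lambda^mV_m$, and this term is the whole higher homology. Finally, $V_{p-1}$ is the odd line. Its Koszul complex has basis $y^j,xy^j$, with $d(y^j)=jxy^{j-1}$. The higher homology has basis $xy^{pj-1},y^{pj}$, $j\ge1$, and only $xy^{p-1}$ can have degree $\le4$.

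Parts (2)--(4) now follow from the K\"unneth formula. For the naturality in (4), note that on these objects $H_3(\Kos(-))$ preserves direct sums, and sends a scalar $a$ to $a^p$.
\end{proof}

By Lemma \ref{koszul}(1), a graded Hopf algebra quotient of $\overline SX$ which contains $X$ equals $\overline SX$. We draw two conclusions.

First, let $\h\subset\Lie(G)$ be either all of $\Lie(G)$ or an invariantless Lie subalgebra. Then the Hopf subalgebra $u(\h)\subset kG$ generated by $\h$ satisfies $\gr u(\h)=\overline S\h$, since $p$th powers of primitive elements are primitive. In particular, it is the group algebra of a connected subgroup with Lie algebra $\h$. If $\h$ is invariantless then $\overline S\h=S\h$, so $u(\h)$ is the enveloping algebra $U(\h)$.

Second, let $K$ be connected, with invariantless Lie algebra $\h$. Filtering $\cO(K)$ by powers of the augmentation ideal, and then comparing lengths, we get
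\begin{equation}\label{pbw}
\gr\cO(K)=S\h^*,\qquad kK=U(\h).
\end{equation}

\subsection{Lie algebra homology}
Let $H_\bullet(\g)$ be the homology of the Chevalley--Eilenberg complex $\Lambda^\bullet\g$.

\begin{proposition}\label{kostant}
Let $G$ be linearly reductive, and $\g=\Lie(G)$. Then
$$H_n(\g)\cong H_n(\Kos(\g)),\qquad n\le3.$$
The isomorphism can be chosen equivariant for any given finite group of automorphisms of $G$ of order prime to $p$.
\end{proposition}

\begin{proof}
Let $u=u(\g)$, and let $P=u\ot\Lambda\g$ be the smash product for the adjoint action. Write $\xi_x$ for $x\in\g$ regarded as an element of $\Lambda^1\g$. Then $P$ is generated by $u$ and the $\xi_x$, subject to the relations $x\xi_y-\xi_yx=\xi_{[x,y]}$ and $\xi_x\xi_y+\xi_y\xi_x=0$. They are respected by the odd derivation with $d|_u=0$ and $d\xi_x=x$. So $P$ is a differential graded algebra, and $\one\ot_uP$ is the Chevalley--Eilenberg complex.

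Since $x=d\xi_x$, the Lie algebra $\g$ acts by zero on $H_\bullet(P)$. Since $u$ is the group algebra of a subgroup of $G$, its modules are semisimple. Hence
$$H_\bullet(\g)=\one\ot_uH_\bullet(P)=H_\bullet(P).$$

Filter $P$ by weight, so that $\gr P=\Kos(\g)$. We get a multiplicative spectral sequence from $H_\bullet(\Kos(\g))$ to $H_\bullet(P)$ whose differentials lower the weight. The class of $1$ survives, because $H_0(P)=\one$. By Lemma \ref{koszul}(2), all differentials vanish on classes of weight $p$, and therefore on all classes of degree $\le4$. So $\gr H_n(P)=H_n(\Kos(\g))$ for $n\le3$. The filtration splits equivariantly by Maschke's theorem.
\end{proof}

Part (2) of the next lemma is classical for ordinary semisimple Lie algebras \cite{kz}.

\begin{lemma}\label{forms}
Let $K$ be connected and linearly reductive, with invariantless Lie algebra $\g$.
\begin{enumerate}
\item We have $\g=[\g,\g]$, and ${\rm ad}:\g\to{\rm Der}(\g)$ is an isomorphism.
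\item We have $(\Lambda^2\g^*)^\g=(\Lambda^4\g^*)^\g=0$, and $b\mapsto b(x,[y,z])$ is an epimorphism $(S^2\g^*)^\g\to(\Lambda^3\g^*)^\g$.
\item $V_2$ does not occur in $\g$. The object $(\Lambda^3\g^*)^\g$ is dual to $\Hom(V_3,\g)^{(1)}\ot\one$, equivariantly in the sense of Proposition \ref{kostant}.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Proposition \ref{kostant} and Lemma \ref{koszul}(3), $H_1(\g)=0$, so $\g$ is perfect. By \eqref{pbw}, all $\g$-modules are semisimple. Hence the center of $\g$ is a direct summand, so it is zero. For $X\in\Ver_p$, a morphism $X\to{\rm Der}(\g)$ defines an extension of $\one$ by $X^*\ot\g$. This extension splits, so the morphism factors through ${\rm ad}$.

(2) Cartan's formula shows that $\g$ acts trivially on the cohomology of $\Lambda^\bullet\g^*$. Invariant forms are closed, since $2d$ is the sum over dual bases of exterior multiplications composed with Lie derivatives.

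Let $\omega$ be an invariant alternating $n$-form, with values in any object of $\Ver_p$. Then $x\mapsto\iota_x\omega$ is an equivariant map from $\g$ to closed $(n-1)$-forms. As $\g$ is perfect, it lands in exact forms. By semisimplicity, $\iota_x\omega=d(b(x))$ for an equivariant map $b$ from $\g$ to $(n-2)$-forms.

If $n=2$, this gives $\omega=0$. If $n=3$, it gives $\omega(x,y,z)=-b(x,[y,z])$ for an invariant bilinear form $b$, and $b$ is symmetric by the case $n=2$. If $n=4$, it gives
$$-\omega(x,y,z,w)=b(x;[y,z],w)+b(x;[z,w],y)+b(x;[w,y],z).$$
Set $y=x$, i.e., symmetrize in $x$ and $y$. The left side vanishes, and the first and third terms on the right cancel by the invariance of $b$ under $x$. Thus $b(x;[z,w],x)=0$. Since $\g$ is perfect, $b$ is an invariant alternating $3$-form. So $b(x)=\iota_xb$ is closed, and $\omega=0$.

(3) By semisimplicity and the first paragraph of the proof of (2), the cohomology of $\Lambda^\bullet\g^*$ is $(\Lambda^\bullet\g^*)^\g$. As $p\ge5$, it is dual to $H_\bullet(\g)$ in degrees $\le3$. In particular $H_2(\g)=0$. Now apply Proposition \ref{kostant} and Lemma \ref{koszul}(3),(4).
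\end{proof}

\subsection{The structure of $G$}
The nontrivial simple summands of $\cO(G)$ generate a nilpotent ideal, because their symmetric algebras are finite. Hence, as for ordinary group schemes, $G=G^\circ\rtimes\Gamma$, where $G^\circ$ is connected and $\Gamma=G(k)$.

\begin{proposition}\label{structure}
Let $G$ be linearly reductive. Then $|\Gamma|$ is prime to $p$, and $G^\circ=K\times Z$, where $K$ and $Z$ are normal in $G$, $\Lie(K)$ is invariantless, and $Z$ is an ordinary diagonalizable group scheme.
\end{proposition}

\begin{proof}
The first claim holds because $\Gamma$ is linearly reductive. Let $\g=\Lie(G)$ and $\h=[\g,\g]$. By Proposition \ref{kostant} and Lemma \ref{koszul}(3), $\g/\h\cong\Hom(\one,\g)\ot\one$. So $\h$ is invariantless. Let $K$ be the normal subgroup with $kK=u(\h)$.

Let $\overline G$ and $Z$ be the image and the kernel of the adjoint representation of $G^\circ$ on $\h$. By Lemma \ref{forms}(1), $\Lie(\overline G)\subset{\rm Der}(\h)=\h$. So $K\to\overline G$ is an isomorphism on Lie algebras, and hence an isomorphism by \eqref{pbw}. Since $K$ and $Z$ are both normal in $G$, we get $G^\circ=K\times Z$.

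Now $\Lie(Z)\cong\g/\h$ is a multiple of $\one$, and its dual generates $\cO(Z)$. So $Z$ is an ordinary group scheme. It is connected and linearly reductive, hence diagonalizable by Nagata's theorem.
\end{proof}

\section{The proof of Theorems \ref{main} and \ref{modular}}

Let $\cC$ be a symmetric fusion category over $k$, and assume for now that $p\ge5$. By \cite[Theorem 1.5]{o} there is a symmetric tensor functor $F:\cC\to\Ver_p$. By Tannakian reconstruction \cite[Section 8]{de1}, $F(L)=\cO(G)$ for a finite group scheme $G$ in $\Ver_p$. Moreover, $F$ induces a fully faithful functor $\cC\to\Rep(G)$, which sends $L$ to $\cO(G)$ with the adjoint action. The regular representation of $G$ is
\begin{equation}\label{pw}
\cO(G)=\bigoplus_{X\ \rm simple}F(X)\ot F(X)^*,
\end{equation}
with $G$ acting on the first factors. So $\cC\boxtimes\Ver_p\to\Rep(G)$ is surjective, and $G$ is linearly reductive. Write $G=(K\times Z)\rtimes\Gamma$ as in Proposition \ref{structure}.

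In Sections \ref{coh}--\ref{ring} we assume that $Z=1$. Thus $\g:=\Lie(G)$ is invariantless. Through the adjoint action we also regard $\g$ as an object of $\cC$.

\subsection{Counting obstructions}\label{coh}
Let $L^\circ$ be the local factor of $L$ with $F(L^\circ)=\cO(K)$. Since $\cC$ is semisimple, we can lift the cotangent space $\g^*$ to a subobject of the augmentation ideal of $L^\circ$. By \eqref{pbw}, this gives an isomorphism of augmented algebras $S\g^*\cong L^\circ$ in $\cC$.

\begin{lemma}\label{count}
\begin{enumerate}
\item For $n\le3$, the antisymmetrization $\Lambda^n\g^*\to L^{\ot n}$ induces an isomorphism $\Lambda^n\g^*\cong\Tor_n^L(\one,\one)$.
\item $\dim H^4(\cC)\le\dim\Hom(V_3,\g)^\Gamma\le\dim\Hom_\cC(\one,S^2\g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may compute $\Tor$ over $L^\circ=S\g^*$. By Lemmas \ref{forms}(3) and \ref{koszul}, the complex $\Kos(\g^*)$ is exact in degrees $1$ and $2$. Its third homology is
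$$Y=\Hom(V_3,\g^*)^{(1)}\ot\one,$$
and it has weight $p>3$. Lift $Y$ to a subobject of the cycles, and adjoin $S\g^*\ot Y$ to the term of degree $4$. We obtain the terms of degree $\le4$ of a free resolution of $\one$ in $\cC$, and their differentials vanish modulo the augmentation ideal. So $\Tor_n=\Lambda^n\g^*$ for $n\le3$, and $\Tor_4$ is a quotient of $\Lambda^4\g^*\oplus Y$. Antisymmetrization is a chain map from the Koszul complex to the bar resolution, which proves (1).

By Lemma \ref{forms}(2), the object $\Lambda^4\g^*\in\cC$ does not contain $\one$. Thus
$$\dim H^4(\cC)\le\dim\Hom(V_3,\g^*)^\Gamma=\dim\Hom(V_3,\g)^\Gamma.$$
By Lemma \ref{forms}(3), this number equals $\dim\Hom_\cC(\one,\Lambda^3\g^*)$. By Lemma \ref{forms}(2), it is at most $\dim\Hom_\cC(\one,S^2\g^*)=\dim\Hom_\cC(\one,S^2\g)$.
\end{proof}

\subsection{Lifting the braiding}
Next we show that the hexagon equations add no obstructions. The device of absorbing their defect into the associator is Drinfeld's \cite[Section 3]{dr}.

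Since $\cC$ is symmetric, we can view all cochains in $n$ variables as morphisms $L^{\ot n}\to\one$, and permute their arguments. Let $[f]$ be the restriction of such a cochain to $(\g^*)^{\ot n}$. Let $\Alt$ denote the alternating sum over all permutations, and $\Alt_{ij}$ the alternating sum over the permutations of the arguments $i$ and $j$.

\begin{proposition}\label{hexagon}
\begin{enumerate}
\item Let $R'\to R$ be a small extension. A lift of $\cC$ over $R$ extends to $R'$ as soon as its associator does.
\item A lift of $\cC$ over $k[\eps]/(\eps^2)$ whose braiding is symmetric is trivial.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose an associator over $R'$ satisfying the pentagon equation, and define $h',h''$ by \eqref{defects}. By Lemmas \ref{double} and \ref{count}(1), the third cohomology of the total complex is
$$\Hom(\Lambda^2\g^*\ot\g^*,\one)\oplus\Hom(\g^*\ot\Lambda^2\g^*,\one).$$
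The class of $(h',h'')$ has components $[\Alt_{12}h']$ and $[\Alt_{23}h'']$.

Define $y$ as the defect of the Yang--Baxter equation:
\begin{align*}
\eps y={}&(c_{X_2,X_3}\ot1)(1\ot c_{X_1,X_3})(c_{X_1,X_2}\ot1)\\
&-(1\ot c_{X_1,X_2})(c_{X_1,X_3}\ot1)(1\ot c_{X_2,X_3}).
\end{align*}
Naturality of $c$ gives
\begin{align*}
c_{X_2X_1,X_3}(c_{X_1,X_2}\ot1)&=(1\ot c_{X_1,X_2})c_{X_1X_2,X_3},\\
(c_{X_2,X_3}\ot1)c_{X_1,X_2X_3}&=c_{X_1,X_3X_2}(1\ot c_{X_2,X_3}).
\end{align*}
Substituting \eqref{defects}, we find that
$$y=\Alt_{12}h'=-\Alt_{23}h''.$$
So $[y]$ is totally antisymmetric, and the braiding extends if and only if $[y]=0$.

Now multiply the associator by $1+\eps\phi$, where $\phi$ is a $3$-cocycle. This preserves the pentagon equation. It changes $h'$ by
$$\pm(\phi_{X_1,X_2,X_3}-\phi_{X_1,X_3,X_2}+\phi_{X_3,X_1,X_2}),$$
and hence changes $[y]$ by $\pm[\Alt\phi]$. By Lemma \ref{count}(1), the map $\phi\mapsto[\Alt\phi]$ is an isomorphism $H^3(\cC)\cong\Hom(\Lambda^3\g^*,\one)$. So we can arrange that $[y]=0$.

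(2) Let the associator and the braiding be those of $\cC$ multiplied by $1+\eps\phi$ and $1+\eps b$. The hexagon equations hold, so $[\Alt\phi]=0$ by the above. Thus $\phi$ is a coboundary, and after a twist we may assume that $\phi=0$. Then $d'b=d''b=0$, which implies that $b$ is a $2$-cocycle in $C^2(\one)$. Symmetry of the braiding means that $b_{21}=-b$. A twist $1+\eps j$ changes $b$ by $\pm(j-j_{21})$. So one of the twists $1\pm\eps b/2$ removes $b$ and keeps $\phi=0$.
\end{proof}

\subsection{The versal ring}\label{ring}
We write $c^2$ for the double braiding $c_{Y,X}c_{X,Y}$. Every lift of $\cC$ has a canonical ribbon structure, obtained as follows. Let $u$ and $u'$ be the Drinfeld morphisms $X\to X^{**}$ of its braiding and of the inverse braiding. Then $z:=u^{-1}u'$ satisfies $z_{XY}=(z_X\ot z_Y)(c^2)^2$ and $z_{X^*}=z_X^*$ (see \cite[Section 8.9]{egno}). It reduces to the identity, since $\cC$ is symmetric. As $p$ is odd, $z$ has a unique square root $\theta$ which reduces to the identity. By uniqueness of such square roots,
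\begin{equation}\label{ribbon}
\theta_{XY}=(\theta_X\ot\theta_Y)c^2,\qquad\theta_{X^*}=\theta_X^*.
\end{equation}

\begin{lemma}\label{rigid}
If the coefficient ring $R$ is a domain of characteristic $p$, then the braiding of every lift of $\cC$ over $R$ is symmetric.
\end{lemma}

\begin{proof}
The values of a homomorphism from the Grothendieck ring of $\cC$ to $R$ are algebraic over $\mathbb{F}_p$, so they lie in $k\subset R$. Hence such a homomorphism is determined by its reduction.

For simple $Y$, let $s_Y(X)\in R$ be the scalar by which the partial trace over $X$ of the double braiding acts on $Y$. Then $s_Y$ and $\dim$ are homomorphisms with the same reduction, so they are equal. Taking traces in \eqref{ribbon}, we see that $X\mapsto{\rm Tr}(\theta_X)$ is also a homomorphism. So it too equals $\dim$. Simple objects of $\cC$ have nonzero dimension \cite[Proposition 4.8.4]{egno}. Therefore $\theta=1$, and $c^2=1$.
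\end{proof}

\begin{proposition}\label{ci}
Let $s=\dim\Hom(V_3,\g)^\Gamma$. The versal ring $R$ of $\cC$ is finite and flat over $W$, and has the form $W[[x_1,\dots,x_s]]/(f_1,\dots,f_s)$. In particular, $\cC$ lifts to characteristic zero.
\end{proposition}

\begin{proof}
Let $t$ be the dimension of the space of classes of lifts over $k[\eps]/(\eps^2)$. Write $R=P/J$, where $P=W[[x_1,\dots,x_t]]$ has maximal ideal $\m$, and $J\subset(p)+\m^2$. Let $r=\dim J/\m J$ be the minimal number of generators of $J$. We prove three inequalities.

First, $s\le t$. Indeed, a morphism $\one\to S^2\g$ defines a symmetric cochain $b\in C^{1,1}$ with $d'b=d''b=0$. Then $c(1+\eps b)$ is a braiding, with double braiding $1+2\eps b$. Twists do not change the double braiding of a lift over $k[\eps]/(\eps^2)$. So $t\ge\dim\Hom_\cC(\one,S^2\g)$, and we apply Lemma \ref{count}(2).

Second, $r\le s$. Here we use the standard count of relations, as in \cite{maz}. The obstruction to extending the versal associator to $P/\m J$ is an element of $H^4(\cC)\ot J/\m J$. Suppose it is killed by a nonzero linear form on $J/\m J$, with kernel $J'/\m J$. By Proposition \ref{hexagon}(1), the versal lift then extends to the small extension $R'=P/J'$. Versality gives a homomorphism $R\to R'$ inducing the identity on $P/((p)+\m^2)$. It is therefore surjective. Its composition with $R'\to R$ is a surjective endomorphism of a Noetherian ring, hence is injective. So $R'\to R$ is injective, a contradiction. Thus $r\le\dim H^4(\cC)$, and we apply Lemma \ref{count}(2) again.

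Third, $t\le r$. By Proposition \ref{hexagon}(2) and Nakayama's lemma, the matrix entries of $c^2-1$ generate the maximal ideal of $R/pR$. By Lemma \ref{rigid}, they lie in every prime ideal of $R/pR$. So $R/pR$ is Artinian, and Krull's height theorem gives $t\le r$.

Hence $r=s=t$. If $f_1,\dots,f_s$ generate $J$, then $f_1,\dots,f_s,p$ is a system of parameters of the regular local ring $P$, so it is a regular sequence. Thus $p$ is not a zero divisor in $R$. Since $R$ is complete and $R/pR$ is Artinian, $R$ is finite over $W$. Finally, $R[1/p]\ne0$ maps onto a finite extension of $W[1/p]$, and this map sends $R$ into the ring of integers.
\end{proof}

\subsection{End of the proof}
We now drop the assumption $Z=1$.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{center}, we may assume that $\cC$ is symmetric.

Consider first a category of the form $\Rep(Z\rtimes\Gamma,\epsilon)$. Here $Z$ is connected and diagonalizable, $\Gamma$ has order prime to $p$, and the symmetry is modified by a central element $\epsilon\in\Gamma$ with $\epsilon^2=1$. Its objects are $\Gamma$-equivariant vector spaces graded by the character group of $Z$. Replacing vector spaces by free $W$-modules, we get a symmetric lift over $W$.

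If $p\le3$ then $\cC$ is of this form. Indeed, by \cite[Theorem 1.5]{o} it is Tannakian for $p=2$ and super-Tannakian for $p=3$. A linearly reductive supergroup scheme in odd characteristic is purely even \cite{mas}, so Nagata's theorem applies in both cases.

Let $p\ge5$. Let $\cC_1$ and $\cC_2$ be the subcategories of $\cC$ on which $Z$ and $K$, respectively, act trivially, and let $\cE=\cC_1\cap\cC_2$. The invariants of a normal subgroup in a simple representation are zero or everything. So by \eqref{pw}, the group schemes attached to $\cC_1$, $\cC_2$ and $\cE$ are $K\rtimes\Gamma$, $Z\rtimes\Gamma$ and $\Gamma$.

By Proposition \ref{ci}, $\cC_1$ has a lift $\widetilde\cC_1$ over some ring of integers $O$. For simple $X\in\cC_2$ the object $F(X)\ot F(X)^*$ is a multiple of $\one$, so $F(X)\in\sVec$. Hence $\cC_2=\Rep(Z\rtimes\Gamma,\epsilon)$ for some $\epsilon$, and $\cC_2$ has a symmetric lift $\widetilde\cC_2$ over $O$. It remains to glue these lifts along $\cE$.

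Since $F(L_\cE)=\cO(\Gamma)$, we have $\Tor_n^{L_\cE}(\one,\one)=0$ for $n>0$. By Proposition \ref{extend} for $\Vect\subset\cE$, we may identify the two lifts of $\cE$ with one symmetric lift $\widetilde\cE$. We claim that $\widetilde\cE$ lies in the M\"uger center of $\widetilde\cC_1$. By induction over small extensions, we may assume that the double braiding of $X\in\cE$ and $Y\in\cC_1$ is $1+\eps b_{X,Y}$. For fixed $Y$, the hexagon equations say that $b_{-,Y}$ is a $1$-cocycle in $\Hom(B_\bullet(L_\cE),Y\ot Y^*)$. It therefore factors through $\Tor_1^{L_\cE}(\one,\one)=0$, which proves the claim.

The algebras $\cO(G/Z)$ and $\cO(G/K)$ generate $\cO(G)$, so the braided tensor functor $T:\cC_1\boxtimes\cC_2\to\cC$ given by the tensor product is surjective. Its right adjoint sends $\one$ to the commutative algebra
$$A=\bigoplus_{X\in\cE\ \rm simple}X\boxtimes X^*.$$
Thus $\Hom(TU,TV)=\Hom(U,V\ot A)$, and $\cC$ is the idempotent completion of the braided category of free $A$-modules in $\cC_1\boxtimes\cC_2$.

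In the same way, the right adjoint of the symmetric functor $\widetilde\cE\boxtimes\widetilde\cE\to\widetilde\cE$ produces a commutative algebra $\widetilde A$ which lifts $A$. It lies in the M\"uger center of $\widetilde\cC_1\boxtimes\widetilde\cC_2$, so free $\widetilde A$-modules form a braided category. Its morphism modules are free over $O$ and reduce to those for $A$. Since $O$ is complete, idempotents lift. The idempotent completion of this category is therefore a lift of $\cC$ over $O$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{modular}]
In the notation above, the hypothesis gives $\cC_2=\Vect$. So $Z$ and $\Gamma$ are trivial, and (1) is Proposition \ref{ci}.

For (2), the generic fiber is ribbon by \eqref{ribbon}. Its M\"uger center is a symmetric fusion category in characteristic zero, so its objects have integer Frobenius--Perron dimension \cite{de2}. The same is then true for the fusion subcategory of $\cC$ with the same simple objects.

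If an object of $\Ver_p$ has integer Frobenius--Perron dimension, then so do its simple summands, since each of their dimensions bounds the absolute values of its conjugates. Hence the object lies in $\sVec$. So the subcategory in question is super-Tannakian, and it equals $\Vect$. Thus the generic fiber has trivial M\"uger center, i.e., it is modular.
\end{proof}

\end{document}
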